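\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\parbf}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\const}{\mathrm{const}}
\newcommand{\ex}{\operatorname{ex}}

\begin{document}
\title{Tree comparison up to a constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that Alexandrov's comparison implies the comparison for all trees, provided that one allows a constant factor and replaces the Hilbert space by $\ell^q$ with $q>2$.
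The constant depends only on $q$.
We also show that a length space is a Lipschitz quotient of a subset of a superreflexive Banach space if and only if it is Markov convex.
\end{abstract}

\section{Introduction}

The distance between two points of a metric space is written as $|a-b|$.
A map is \emph{short} if it does not increase distances.
The Hilbert space is denoted by $\HH$.

\parbf{Comparison with a constant.}
Let $T$ be a finite tree, $E$ a Banach space and $C\ge1$.
A metric space $X$ satisfies the \emph{$T$-tree comparison in $E$ with constant $C$} if for every array of points $a_v\in X$, indexed by the vertices of $T$, there is a \emph{model array} $\tilde a_v\in E$ such that
\begin{align*}
|\tilde a_v-\tilde a_w|&\ge |a_v-a_w| &&\text{for all $v$ and $w$,}\\
|\tilde a_v-\tilde a_w|&\le C\cdot |a_v-a_w| &&\text{for adjacent $v$ and $w$.}
\end{align*}

The case $E=\HH$, $C=1$ is the tree comparison of Nina Lebedeva, Anton Petrunin and Vladimir Zolotov \cite{LPZ}.
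For the tripod it is nonnegative curvature in the sense of Alexandrov.
For all trees at once it characterizes, among separable spaces, the targets of submetries from subsets of $\HH$.
The second condition is much stronger.
According to \cite{LPZ}, one tree with seven vertices already forces a Riemannian manifold to satisfy the Ma--Trudinger--Wang condition.

So, how far can a nonnegatively curved space be from a quotient of the Hilbert space?
Our first theorem gives an answer that does not depend on the space or on its dimension.

\begin{theorem}\label{thm:alexandrov}
Let $X$ be a length space with nonnegative curvature in the sense of Alexandrov.
\begin{enumerate}[(i)]
\item For every $q>2$, the space $X$ satisfies all tree comparisons in $\ell^q$ with a constant $C(q)$ that depends only on $q$.
\item There is an absolute constant $C$ with the following property.
For every finite tree and every array $a_v\in X$ there is an array $\tilde a_v\in\HH$ such that $|\tilde a_v-\tilde a_w|\le C\cdot|a_v-a_w|$ for adjacent $v$ and $w$, and
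\[|\tilde a_v-\tilde a_w|\ge \frac{d}{\log^2(2\lambda/d)}\]
whenever $d=|a_v-a_w|>0$.
Here $\lambda$ is the sum of the distances in $X$ along the path of the tree from $v$ to $w$.
\end{enumerate}
\end{theorem}

We do not know whether (i) holds for $q=2$, or equivalently whether the logarithm in (ii) can be removed.

The theorem cannot be proved by embedding $X$ itself.
Alexandr Andoni, Assaf Naor and Ofer Neiman \cite{ANN} showed that the Wasserstein space over $\mathbb R^3$, which is nonnegatively curved, does not embed in any $\ell^q$ with $1<q<\infty$, even coarsely.
Nor can it be proved by embedding the tree.
For a tree with $n$ vertices and $q\ge 2$, this gives a constant of order $(\log\log n)^{1/q}$; the bound is due to Ji\v{r}\'{\i} Matou\v{s}ek \cite{matousek}, and by the result of Jean Bourgain \cite{bourgain} it has to grow with $n$.

Summing over the coordinates of $\ell^q$, we get that every inequality of tree type passes from the real line to Alexandrov spaces.

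\begin{corollary}
Let $q>2$ and $b_{vw},c_{vw}\ge0$.
Assume that $c_{vw}=0$ unless $v$ and $w$ are adjacent in a finite tree, and that
\[\sum b_{vw}\cdot|a_v-a_w|^q\le \sum c_{vw}\cdot|a_v-a_w|^q\]
for all real numbers $a_v$.
Then the same inequality, with the right hand side multiplied by $C(q)^q$, holds in every nonnegatively curved length space.
\end{corollary}

\parbf{Lipschitz quotients.}
A space $X$ is a \emph{Lipschitz quotient} of $Y$ if there are a surjective Lipschitz map $\pi\colon Y\to X$ and a constant $C$ with the following property:
for any $y\in Y$ and $x\in X$ there is $y'\in\pi^{-1}(x)$ such that $|y-y'|\le C\cdot|\pi(y)-x|$.
This is the bi-Lipschitz counterpart of a submetry.

There is a known obstruction to being a Lipschitz quotient of a subset of a uniformly convex space.
Let $(Z_t)_{t\in\ZZ}$ be a Markov chain.
Denote by $\tilde Z_t(s)$ the process that coincides with $Z_t$ for $t\le s$ and evolves independently, by the same rule, after that.
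Let $p\ge2$.
The space $X$ is \emph{Markov $p$-convex} with constant $\Pi$ if
\begin{equation}\label{eq:markov}
\sum_{k\ge0}\sum_{t\in\ZZ}\frac{\EE\,|f(Z_t)-f(\tilde Z_t(t-2^k))|^p}{2^{kp}}
\le\Pi^p\cdot\sum_{t\in\ZZ}\EE\,|f(Z_t)-f(Z_{t-1})|^p
\end{equation}
for every chain and every map $f$ from its states to $X$.

This notion was introduced by James Lee, Assaf Naor and Yuval Peres \cite{LNP}.
We use it in the form given by Manor Mendel and Assaf Naor \cite{MN}, who proved two facts.
A Banach space is Markov $p$-convex if and only if it has an equivalent norm with modulus of convexity of power type $p$; and Markov $p$-convexity passes to Lipschitz quotients.
We show that for length spaces there are no other obstructions.

\begin{maintheorem}\label{thm:main}
For a length space $X$ the following conditions are equivalent.
\begin{enumerate}[(a)]
\item $X$ is Markov $p$-convex for some $p\in[2,\infty)$.
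\item For some $q\in[2,\infty)$ and some $C$, the space $X$ satisfies all tree comparisons in $\ell^q$ with constant $C$.
\item $X$ is a Lipschitz quotient of a subset of $L^q(\mu)$ for some $q\in[2,\infty)$ and some measure $\mu$.
\item $X$ is a Lipschitz quotient of a subset of a superreflexive Banach space.
\end{enumerate}
Moreover, if (a) holds with constant $\Pi$, then (b) and (c) hold for every $q>p+1$, with constants that depend only on $p$, $q$ and $\Pi$.
\end{maintheorem}

The closest earlier result known to us is the theorem in \cite{LNP} that a geodesic tree admits a bi-Lipschitz embedding in $\HH$ if and only if it is Markov $2$-convex.
For a geodesic tree $X$, condition (b) says that its finite subtrees embed in $\ell^q$ with bounded distortion.
So the main theorem extends this result from trees to all length spaces, with a loss in the exponent.
It applies, for example, to all Carnot groups; they are Markov convex by a theorem of Sean Li \cite{li}.

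\parbf{Forks.}
The loss in the exponent becomes arbitrarily small if convexity holds pointwise.
Define the \emph{excess} of a triple by
\[\ex(w,z,x)=|w-z|^p+|z-x|^p-2^{1-p}\cdot|w-x|^p;\]
it is nonnegative.
We say that $X$ satisfies the \emph{$p$-fork inequality} with constant $K$ if
\begin{equation}\label{eq:fork}
|x-y|^p\le K\cdot\bigl(\ex(w,z,x)+\ex(w,z,y)\bigr)
\end{equation}
for all $w,z,x,y\in X$.
This inequality is used in \cite{MN} to prove Markov convexity.
It holds for every norm with modulus of convexity of power type $p$.
It also holds, with $p=2$, in nonnegatively curved spaces; their Markov $2$-convexity was observed by Tim Austin and Assaf Naor, see \cite{ANN}.

\begin{theorem}\label{thm:fork}
Let $X$ be a length space that satisfies the $p$-fork inequality with constant $K$, and let $q>p\ge2$.
Then $X$ satisfies all tree comparisons in $\ell^q$ with a constant that depends only on $p$, $q$ and $K$.
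Moreover, $X$ is a Lipschitz quotient of a subset of $L^q(\mu)$ for some $\mu$.
\end{theorem}

One cannot take $2\le q<p$ here, since $L^p$ is not Markov $q$-convex.
Together with the results of \cite{MN} quoted above, we get the following.

\begin{corollary}
Let $B$ be a superreflexive Banach space.
The infimum of $q\ge2$ such that $B$ is a Lipschitz quotient of a subset of an $L^q$-space equals the infimum of $p\ge2$ such that $B$ has an equivalent norm with modulus of convexity of power type $p$.
\end{corollary}

In particular, for $1<r<2<q$ the space $\ell^r$ is a Lipschitz quotient of a subset of an $L^q$-space.
The word ``subset'' is essential.
By a theorem of Bates, Johnson, Lindenstrauss, Preiss and Schechtman \cite{BJLPS}, a Banach space that is a Lipschitz quotient of the whole $L^q$ has type $2$.

\parbf{Structure of the proofs.}
We think of a branch of the tree as a point moving in $X$, and try to forecast its motion at every time scale.
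Forecasts are defined in Section~\ref{sec:forecasts}.
In Section~\ref{sec:model} we show that a forecast that is rarely wrong produces a model array.
Such forecasts are constructed from the fork inequality in Section~\ref{sec:forks} and from Markov convexity in Section~\ref{sec:markov}; these two sections are independent.
The proofs are assembled in Section~\ref{sec:quotients}.

\section{Forecasts}\label{sec:forecasts}

\parbf{Unit edges.}
Let $a_v$ be an array in a length space $X$.
An edge whose ends carry the same point can be contracted.
After that, we rescale $X$ so that the shortest edge has length $1$.
The ends of an edge of length $l$ can be joined by a curve of length at most $2l$.
Therefore the edge can be replaced by a chain of at most $3l$ edges, each of length at most $1$.

This reduces the problem to the following setting, at the cost of a factor $3$ in the constants.
We are given a finite tree $T$ with edges of unit length and a short map $f$ from its vertices to $X$.
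We need a map $\Phi$ from the vertices to $\ell^q$ that has a controlled Lipschitz constant and satisfies $|\Phi(x)-\Phi(y)|\ge|f(x)-f(y)|$.
The distance in the tree will be denoted by $|x-y|_T$.

\parbf{Branches.}
Choose a root of $T$, and let the \emph{height} of a vertex be its distance to the root.
Fix a number $N=2^n\ge2$ that is larger than all the heights.

Attach an infinite ray to each vertex without children, and one more ray to the root.
The vertices of the last ray get the heights $-1,-2,\dots$
Extend $f$ so that it is constant on each ray.
A \emph{branch} is a path $\gamma$ in the extended tree, parametrized by $\ZZ$, such that $\gamma(t)$ has height $t$.
There are finitely many branches, and each vertex lies on at least one of them.
Note that the vertex $\gamma(s)$ determines $\gamma(t)$ for all $t\le s$.

\parbf{Blocks.}
All intervals below consist of integers.
A \emph{block} is an interval
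\[B=[s,s+2^k)\subset[-N,N),\qquad 0\le k\le n,\quad s\in 2^k\ZZ.\]
We write $|B|=2^k$ and $s(B)=s$.
The next interval of the same length,
\[W(B)=[s+2^k,s+2^{k+1}),\]
will be called the \emph{window} of $B$.
For two branches, set
\[\rho_B(\gamma,\gamma')=\frac1{|B|}\cdot\max_{t\in W(B)}|f(\gamma(t))-f(\gamma'(t))|.\]
This is a pseudometric.
If $\gamma$ and $\gamma'$ meet at the height $s(B)$, then $\rho_B(\gamma,\gamma')\le4$.

A \emph{forecast} assigns a branch through $v$ to each block $B$ and each vertex $v$ of height $s(B)$.
Given a branch $\gamma$, denote by $\gamma_B$ the branch assigned to $B$ and $\gamma(s(B))$.
The \emph{error} of the forecast is
\[e_B(\gamma)=\rho_B(\gamma,\gamma_B)\le4.\]

We say that a forecast has \emph{modulus} $\omega$ if
\begin{equation}\label{eq:modulus}
\sum_{B\subset I,\ e_B(\gamma)\ge\eps}|B|\le\omega(\eps)\cdot|I|
\end{equation}
for every branch $\gamma$, every block $I$ and every $\eps\in(0,4]$.
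The sum runs over blocks of all lengths.
So \eqref{eq:modulus} says that, on average over $I$, the error reaches $\eps$ at no more than $\omega(\eps)$ scales.

\section{Model arrays}\label{sec:model}

\begin{proposition}\label{prop:model}
Let $T$ and $f$ be as in the previous section.
\begin{enumerate}[(a)]
\item Assume there is a forecast with modulus $M\cdot\eps^{-r}$, and $q>r\ge 1$.
Then there is a map $\Phi\colon T\to\ell^q$, with Lipschitz constant bounded in terms of $M$, $r$ and $q$, such that
\[|\Phi(x)-\Phi(y)|\ge|f(x)-f(y)|.\]
\item Assume there is a forecast with modulus $M\cdot\eps^{-2}\cdot\log(8/\eps)$.
Then there is a map $\Phi\colon T\to\ell^2$, with Lipschitz constant bounded in terms of $M$, such that
\[|\Phi(x)-\Phi(y)|\ge\frac{d}{\log^2(2\cdot|x-y|_T/d)}\quad\text{if}\quad d=|f(x)-f(y)|>0.\]
\end{enumerate}
\end{proposition}

As in the embeddings of trees in \cite{bourgain,matousek,LNP}, different subtrees will move in different coordinates.
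Here a coordinate starts to move when the forecast is revised.
It is important that a revision is known well before the time to which it refers.

\begin{proof}
We prove both parts together; in (b) we set $q=2$.
By $\const$ we denote positive constants that depend only on $M$, $r$ and $q$.

\medskip\noindent\emph{Revisions.}
Let $B\subset[0,N)$ be a block with $|B|<N$.
Denote by $B^+$ the block of length $2|B|$ such that $W(B^+)\supset W(B)$.
It starts at $s(B)-|B|$ or at $s(B)-2|B|$.
Each block arises as $B^+$ for at most two blocks $B$.

Define the \emph{revision} by
\[u_B(\gamma)=\rho_B(\gamma_B,\gamma_{B^+}).\]
It depends only on $B$ and on the vertex $\gamma(s(B))$.
By the triangle inequality,
\[u_B(\gamma)\le e_B(\gamma)+2\cdot e_{B^+}(\gamma)\le12.\]

Let $I\subset[0,N)$ be a block with $|I|<N$.
For $B\subset I$, each of the blocks $B^+$ lies in one of two fixed blocks of length $2|I|$.
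Hence \eqref{eq:modulus} implies that
\begin{equation}\label{eq:revisions}
\sum_{B\subset I,\ u_B(\gamma)\ge\eps}|B|\le5\cdot\omega(\eps/3)\cdot|I|
\end{equation}
for $0<\eps\le12$.

Choose an increasing function $\sigma$ on $[0,12]$ with $\sigma(0)=0$ as follows.
In case (a), fix $\alpha$ such that $r/q<\alpha<1$ and set $\sigma(u)=u^\alpha$.
In case (b), set $\sigma(u)=u\cdot\log^{-3/2}(24/u)$.
In both cases
\[A=5\cdot\sum_{i\ge0}\sigma(12\cdot2^{-i})^q\cdot\omega(2\cdot2^{-i})<\infty.\]
Sorting the revisions by their size and applying \eqref{eq:revisions}, we get
\begin{equation}\label{eq:carleson}
\sum_{B\subset I}|B|\cdot\sigma(u_B(\gamma))^q\le A\cdot|I|.
\end{equation}

\medskip\noindent\emph{The map.}
The map $\Phi$ has coordinates of three kinds.
The first one is the height.
Next, there is a coordinate for each edge of $T$; it equals $1$ at the vertices separated from the root by this edge, and $0$ at the other vertices.
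Finally, there is a coordinate for each pair $(B,v)$, where $B\subset[0,N)$ is a block with $|B|<N$ and $v$ is a vertex of height $s(B)$.
The coordinates of the last kind vanish at the root; we describe their increments along edges.

Consider the edge from $\gamma(\tau)$ to $\gamma(\tau+1)$, where $0\le\tau<N$.
Let $B_0\subset\dots\subset B_{n-1}$ be the blocks that contain $\tau$, with $|B_k|=2^k$.
Call $B_k$ \emph{active} on this edge if
\begin{equation}\label{eq:active}
\sum_{j\le k}\sigma(u_{B_j}(\gamma))^q\le2A.
\end{equation}
For each active block $B_k$, we increase the coordinate $(B_k,\gamma(s(B_k)))$ by $\sigma(u_{B_k}(\gamma))$.
The other coordinates of this kind do not change.
The rule depends only on the vertex $\gamma(\tau)$, so $\Phi$ is well defined.

The active blocks form an initial segment of $B_0,\dots,B_{n-1}$.
Therefore, by \eqref{eq:active}, the map $\Phi$ is $L$-Lipschitz with $L=(2+2A)^{1/q}$.

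Fix a branch $\gamma$ and a block $B\subset[0,N)$ with $|B|=2^k<N$.
By \eqref{eq:carleson}, the average of the left hand side of \eqref{eq:active} over $\tau\in B$ is at most $A$.
Hence $B$ is active for at least half of the values $\tau\in B$.
We arrive at the following property.
\begin{itemize}
\item[$(*)$] The coordinate $(B,\gamma(s(B)))$ is at least $\frac12\cdot|B|\cdot\sigma(u_B(\gamma))$ at the vertices $\gamma(t)$ of $T$ with $t\ge s(B)+|B|$.
It vanishes at every vertex that is not a descendant of $\gamma(s(B))$.
\end{itemize}

\medskip\noindent\emph{Vertices of equal height.}
Let $x=\gamma(t)$ and $y=\gamma'(t)$ be distinct vertices of $T$.
Set
\[d=|f(x)-f(y)|,\qquad D=|\Phi(x)-\Phi(y)|,\qquad R=|x-y|_T.\]
Because of the edge coordinates, $D\ge1$.
Let $t_0\ge0$ be the last height at which $\gamma$ and $\gamma'$ meet; so $R=2\cdot(t-t_0)$.

For $0\le k\le n$, denote by $B^k$ the block of length $2^k$ whose window contains $t$.
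Let $m$ be the least index such that $s(B^m)\le t_0$; it exists since $s(B^n)=-N$.
For $k<m$ we have
\[t_0<s(B^k),\qquad s(B^k)+2^k\le t,\qquad B^{k+1}=(B^k)^+.\]
In particular, $2^m\le R$.
Set $u_k=u_{B^k}(\gamma)$ and $u_k'=u_{B^k}(\gamma')$.

The branches $\gamma$ and $\gamma'$ meet at the height $s(B^m)$, so $\gamma_{B^m}=\gamma'_{B^m}$.
Let us join $f(x)$ to $f(y)$ through the points
\[f(\gamma_{B^0}(t)),\ \dots,\ f(\gamma_{B^m}(t))=f(\gamma'_{B^m}(t)),\ \dots,\ f(\gamma'_{B^0}(t)).\]
Since $s(B^0)=t-1$, the first and the last steps have length at most $2$.
Therefore
\begin{equation}\label{eq:upper}
d\le4+\sum_{k<m}2^k\cdot(u_k+u_k').
\end{equation}
On the other hand, for $k<m$ the two branches are at different vertices at the height $s(B^k)$.
By $(*)$,
\begin{equation}\label{eq:lower}
D^q\ge\sum_{k<m}2^{(k-1)q}\cdot\bigl(\sigma(u_k)^q+\sigma(u_k')^q\bigr).
\end{equation}

In case (a), we get $u_k\le\min\{12,(2D/2^k)^{1/\alpha}\}$.
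Since $\alpha<1$,
\[\sum_{k<m}2^k\cdot u_k\le12\cdot\sum_{2^k\le2D}2^k+2D\cdot\sum_{2^k>2D}\Bigl(\frac{2D}{2^k}\Bigr)^{1/\alpha-1}\le\const\cdot D.\]
The same holds for $u_k'$.
By \eqref{eq:upper}, we get $d\le\const\cdot D$.

In case (b), assume $d>0$ and set $J=\log(2R/d)$; note that $J\ge\log2$.
Regard $2^k\cdot u_k$ and $2^k\cdot u_k'$ as separate terms of \eqref{eq:upper}.
The terms with $2^k\le d/200$ contribute at most $d/4$.
The terms with revision at most $d/(8R)$ also contribute at most $d/4$.
There are at most $\const\cdot J$ remaining terms, and in each of them the revision $u$ satisfies $u\le\const\cdot J^{3/2}\cdot\sigma(u)$.
By \eqref{eq:lower} and the Cauchy--Schwarz inequality, their sum is at most $\const\cdot J^2\cdot D$.
Hence $d\le\const\cdot J^2\cdot D$.

\medskip\noindent\emph{Arbitrary vertices.}
Define $d$, $D$ and $R$ as above for arbitrary $x$ and $y$.
Assume that $x$ is higher than $y$ by $\Delta\ge0$.
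Because of the height coordinate, $\Delta\le D$.
If $d\le2\Delta$, then $d\le2D$.
Otherwise, let $x'$ be the ancestor of $x$ at the height of $y$.
Then
\[|f(x')-f(y)|\ge d/2,\qquad|x'-y|_T\le R,\qquad|\Phi(x')-\Phi(y)|\le(1+L)\cdot D,\]
and the previous step applies to $x'$ and $y$.

So the required inequalities hold up to a constant factor.
It remains to multiply $\Phi$ by a constant.
\end{proof}

\section{Forks}\label{sec:forks}

Fix $p\ge2$.
Given a short map $x\colon\ZZ\to X$ and a block $B$ with $s=s(B)$, set
\[\beta_B(x)=\frac1{|B|^p}\cdot\max_{t\in W(B)}\ex\bigl(x(2s-t),x(s),x(t)\bigr).\]

The following lemma holds in any metric space.
It is a parametrized relative of the estimate for rectifiable curves proved by Guy C. David and Raanan Schul \cite{david-schul}, which goes back to the work of Peter Jones \cite{jones}.

\begin{lemma}\label{lem:excess}
For any short map $x\colon\ZZ\to X$, any block $I$ and any $\theta\in(0,\frac12]$, we have
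\[\sum_{B\subset I,\ \beta_B(x)\ge\theta}|B|\le\const\cdot\frac{\log(1/\theta)}\theta\cdot|I|,\]
where the constant depends only on $p$.
\end{lemma}

\begin{proof}
The numbers $\beta_B(x)$ for $B\subset I$ depend only on the restriction of $x$ to an interval of length $5|I|$.
So we can assume that $x$ is constant to the left and to the right of this interval.

For a set $P=\{\dots<t_i<t_{i+1}<\dots\}\subset\ZZ$ that is unbounded in both directions, define the energy
\[\mathcal E(P)=\sum_i\frac{|x(t_i)-x(t_{i+1})|^p}{(t_{i+1}-t_i)^{p-1}}.\]
By H\"older's inequality, the energy does not decrease when points are added to $P$.
If $s-\tau$ and $s+\tau$ are consecutive points of $P$, then adding $s$ increases the energy by exactly
\begin{equation}\label{eq:gain}
\tau^{1-p}\cdot\ex\bigl(x(s-\tau),x(s),x(s+\tau)\bigr).
\end{equation}
Let $E_j$ be the average of $\mathcal E(a+2^j\ZZ)$ over the residues $a$ modulo $2^j$.
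Then
\[5|I|\ge E_0\ge E_1\ge\dots\ge0.\]

Let $h$ be the least integer such that $2^h\ge6p\cdot4^p/\theta$.
Fix $k$ and set $j=\max\{k-h,0\}$.
Let $n_k$ be the number of blocks $B\subset I$ with $|B|=2^k$ and $\beta_B(x)\ge\theta$.
We claim that
\begin{equation}\label{eq:one-scale}
\tfrac1{12}\cdot n_k\cdot\theta\cdot2^{k-p}\le E_j-E_{k+4}.
\end{equation}
The sum of the right hand sides over all $k\ge0$ is at most $(h+4)\cdot E_0$, so the lemma follows from this claim.

Among the $n_k$ blocks choose at least $n_k/6$ such that the intervals
\[J_B=\bigl(s(B)-3\cdot2^k,\ s(B)+3\cdot2^k\bigr)\]
are disjoint.
For each chosen block, with $s=s(B)$, there is $\tau\in[2^k,2^{k+1})$ such that the excess at the times $s-\tau$, $s$, $s+\tau$ is at least $\theta\cdot2^{kp}$.

Let $a$ be a random residue modulo $2^{k+4}$.
Round $s$ down to $s'\in a+2^j\ZZ$, and round $\tau$ down to $\tau'\in2^j\ZZ$.
Then $\tau'\in[2^k,2^{k+1})$, and the times $s'-\tau'$, $s'$, $s'+\tau'$ lie in $J_B$.
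If $j=0$, then nothing has changed.
Otherwise, each of the three distances in the excess changes by at most $4\cdot2^j$ and stays below $4\cdot2^k$.
So the excess changes by at most
\[3p\cdot(4\cdot2^k)^{p-1}\cdot4\cdot2^j=3p\cdot4^p\cdot2^{kp-h}\le\tfrac12\cdot\theta\cdot2^{kp}.\]
It follows that the value \eqref{eq:gain} for $s'$ and $\tau'$ is at least $\theta\cdot2^{k-p}$.

With probability at least $\frac12$, the interval $J_B$ contains no point of $a+2^{k+4}\ZZ$.
For all chosen blocks with this property, add to $a+2^{k+4}\ZZ$ first the points $s'\pm\tau'$ and then the points $s'$.
The second operation increases the energy by at least $\theta\cdot2^{k-p}$ per block.
The resulting set is contained in $a+2^j\ZZ$.
Taking the expectation, we get \eqref{eq:one-scale}.
\end{proof}

\begin{proposition}\label{prop:fork}
Assume $X$ satisfies the $p$-fork inequality with constant $K$.
Then every short map $f\colon T\to X$ has a forecast with modulus $M\cdot\eps^{-p}\cdot\log(8/\eps)$, where $M$ depends only on $p$ and $K$.
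\end{proposition}

\begin{proof}
To a block $B$ and a vertex $v$, assign a branch $\gamma$ through $v$ with the least value of $\beta_B(f\circ\gamma)$.

Now let $\gamma$ be any branch, $s=s(B)$ and $t\in W(B)$.
The branches $\gamma$ and $\gamma_B$ coincide at the times $2s-t$ and $s$.
Apply \eqref{eq:fork} to
\[w=f(\gamma(2s-t)),\quad z=f(\gamma(s)),\quad x=f(\gamma(t)),\quad y=f(\gamma_B(t)).\]
We get
\[e_B(\gamma)^p\le K\cdot\bigl(\beta_B(f\circ\gamma)+\beta_B(f\circ\gamma_B)\bigr)\le2K\cdot\beta_B(f\circ\gamma).\]
It remains to apply the lemma with $\theta=\min\{\eps^p/(2K),\frac12\}$.
\end{proof}

\section{Markov convexity}\label{sec:markov}

\begin{proposition}\label{prop:markov}
Assume $X$ is Markov $p$-convex with constant $\Pi$.
Then every short map $f\colon T\to X$ has a forecast such that
\begin{equation}\label{eq:strong}
\sum_{B\subset I}|B|\cdot e_B(\gamma)^{p+1}\le M\cdot|I|
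\end{equation}
for every branch $\gamma$ and every block $I$, where $M$ depends only on $p$ and $\Pi$.
In particular, this forecast has modulus $M\cdot\eps^{-p-1}$.
\end{proposition}

First we construct a separate random forecast for each block $I$.
Then we merge these forecasts into one.
In this section the constants depend only on $p$ and $\Pi$.

\begin{lemma}\label{lem:one-block}
Fix a block $I$.
To each block $B\subset I$ and each vertex $v$ of height $s(B)$ one can assign a probability measure $\mu^I_{B,v}$ on the branches through $v$, so that
\begin{equation}\label{eq:one-block}
\sum_{B\subset I}|B|\cdot\int\rho_B(\gamma,\gamma')^{p+1}\,d\mu^I_{B,\gamma(s(B))}(\gamma')\le\const\cdot|I|
\end{equation}
for every branch $\gamma$.
\end{lemma}

\begin{proof}
The left hand side is an affine function on a finite product of simplices, and there are finitely many branches.
By the minimax theorem, it is sufficient to prove the following:
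for any random branch $\gamma$ there are measures $\mu^I_{B,v}$ for which \eqref{eq:one-block} holds in expectation.
Let $\mu^I_{B,v}$ be the law of $\gamma$ conditioned on passing through $v$.
If this event has zero probability, choose the measure arbitrarily.

Let $I=[a,b)$.
Denote by $\hat t$ the point of $[a-2|I|,b+2|I|]$ nearest to $t$.
Since a vertex determines the past of a branch, $Z_t=(t,\gamma(\hat t))$ is a Markov chain.
We map it to $X$ by $f(Z_t)=f(\gamma(\hat t))$.
Set
\[D_k(t)=\EE\,|f(Z_t)-f(\tilde Z_t(t-2^k))|^p.\]
By \eqref{eq:markov},
\begin{equation}\label{eq:chain}
\sum_{k\ge0}\sum_t2^{-kp}\cdot D_k(t)\le5\cdot\Pi^p\cdot|I|.
\end{equation}

Fix a block $B=[s,s+2^k)\subset I$.
Let $\gamma'$ be a copy of $\gamma$ that coincides with it up to the time $s$ and is conditionally independent after that.
The function
\[g(t)=|f(\gamma(t))-f(\gamma'(t))|\]
is $2$-Lipschitz, and $g(s)=0$.
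Let $G=2^k\cdot\rho_B(\gamma,\gamma')$ be its maximum on $W(B)$.
Then $g\ge G/2$ at the point of maximum and at the $\lfloor G/4\rfloor$ preceding times, and all these times lie in $[s,s+2^{k+1})$.
Therefore
\[G^{p+1}\le2^{p+2}\cdot\sum_{s\le t<s+2^{k+1}}g(t)^p.\]

Fix $t$ in this range, and set $s'=t-2^{k+1}$; so $a-2|I|\le s'<s$.
Let $\gamma''$ be a copy of $\gamma$ that coincides with it up to the time $s'$ and is conditionally independent of the pair $(\gamma,\gamma')$ given $\gamma(s')$.
The pairs $(\gamma,\gamma'')$ and $(\gamma',\gamma'')$ have the same law.
By the triangle inequality, $\EE\,g(t)^p\le2^p\cdot D_{k+1}(t)$.
Hence
\[|B|\cdot\EE\,\rho_B(\gamma,\gamma')^{p+1}=2^{-kp}\cdot\EE\,G^{p+1}\le2^{2p+2}\cdot2^{-kp}\cdot\sum_{s\le t<s+2^{k+1}}D_{k+1}(t).\]
Sum these inequalities over $B\subset I$.
For each $k$, every $t$ appears at most twice.
It remains to apply \eqref{eq:chain}.
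\end{proof}

A block $B$ receives advice from every block $I$ that contains it.
To combine the advice we use multiplicative weights.
The rule below is a version of the variable-share algorithm of Mark Herbster and Manfred Warmuth \cite{HW}.

\begin{lemma}\label{lem:weights}
Assume that at the steps $i=1,2,\dots$ we are told the numbers $l_{i,j}\in[0,1]$ for $j=0,\dots,j_0$.
One can choose probability vectors $w_i=(w_{i,j})$, each depending only on the numbers told before step $i$, so that the averages $\bar l_i=\sum_jw_{i,j}\cdot l_{i,j}$ satisfy
\[\sum_{i\in S}\bar l_i\le4\cdot\sum_{i\in S}l_{i,j}+4\cdot(j+2)\]
for every $j$ and every finite set $S$ of consecutive steps.
\end{lemma}

\begin{proof}
Start with any probability vector $w_1$.
Let $w_{i+1}$ be the probability vector proportional to
\[w_{i,j}\cdot(1-\tfrac12\cdot l_{i,j})+2^{-j-3}\cdot\bar l_i.\]
The sum of these numbers over $j$ is at most $1-\frac14\cdot\bar l_i\le e^{-\bar l_i/4}$.
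Also, $1-\frac12\cdot l\ge e^{-l}$ for $l\in[0,1]$.
Therefore
\[w_{i+1,j}\ge e^{\bar l_i/4}\cdot\bigl(w_{i,j}\cdot e^{-l_{i,j}}+2^{-j-3}\cdot\bar l_i\bigr).\]
Set $\Lambda=\sum_{i\in S}\bar l_i$ and $\Lambda_j=\sum_{i\in S}l_{i,j}$.
Iterate the last inequality over $S$.
Since the final weight is at most $1$, we get
\[1\ge2^{-j-3}\cdot e^{-\Lambda_j}\cdot\sum_{i\in S}\bar l_i\cdot\exp\Bigl(\tfrac14\cdot\sum_{i'\in S,\ i'\ge i}\bar l_{i'}\Bigr)\ge2^{-j-3}\cdot e^{-\Lambda_j}\cdot\int_0^\Lambda e^{x/4}\,dx.\]
Hence $e^{\Lambda/4}\le1+2^{j+1}\cdot e^{\Lambda_j}\le2^{j+2}\cdot e^{\Lambda_j}$, and the statement follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:markov}]
Fix a branch $\gamma$.
Let $B$ be a block of length $2^k$, and $v=\gamma(s(B))$.
For $0\le j\le n-k$, denote by $I_j(B)$ the block of length $2^{k+j}$ that contains $B$, and set
\[l_{B,j}=4^{-p-1}\cdot\int\rho_B(\gamma,\gamma')^{p+1}\,d\mu^{I_j(B)}_{B,v}(\gamma')\in[0,1].\]
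This number is determined by the vertex $\gamma(s(B)+2^{k+1})$.

Split the blocks of length $2^k$ into two sequences according to the parity of $s(B)/2^k$, and apply Lemma~\ref{lem:weights} to each sequence.
In each sequence, the starting times of consecutive blocks differ by $2^{k+1}$.
Therefore the obtained weights $w_{B,j}$ depend only on $B$ and $v$.
So does the measure
\[\mu_{B,v}=\sum_jw_{B,j}\cdot\mu^{I_j(B)}_{B,v}.\]

Let $I$ be a block of length $2^m$.
For a block $B\subset I$ of length $2^k$, we have $I=I_{m-k}(B)$.
By Lemma~\ref{lem:weights} and then Lemma~\ref{lem:one-block},
\begin{align*}
\sum_{B\subset I}|B|\cdot\bar l_B
&\le4\cdot\sum_{k\le m}\ \sum_{B\subset I,\ |B|=2^k}|B|\cdot l_{B,m-k}+8\cdot\sum_{k\le m}2^k\cdot(m-k+2)\\
&\le\const\cdot|I|.
\end{align*}

It remains to get rid of the randomness.
Assign to $B$ and $v$ a branch $\gamma_B$ through $v$ that minimizes $\int\rho_B(\gamma_B,\gamma')^{p+1}\,d\mu_{B,v}(\gamma')$.
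The branch $\gamma$ is one of the competitors.
So, by the triangle inequality,
\[e_B(\gamma)^{p+1}\le2^{p+1}\cdot\int\rho_B(\gamma,\gamma')^{p+1}\,d\mu_{B,v}(\gamma')=8^{p+1}\cdot\bar l_B,\]
and \eqref{eq:strong} follows.
\end{proof}

\section{Quotients}\label{sec:quotients}

The next lemma is proved in the same way as its isometric version in \cite{LPZ}.

\begin{lemma}\label{lem:quotient}
If $X$ satisfies all tree comparisons in $\ell^q$ with constant $C$, then $X$ is a Lipschitz quotient of a subset of $L^q(\mu)$ for some measure $\mu$.
\end{lemma}

\begin{proof}
Let $\mathcal T$ be the universal cover of the complete graph with vertex set $X$, and let $f$ be the covering map.
Fix a root of $\mathcal T$.
For each finite subtree that contains the root, choose a model array that sends the root to the origin.
Pass to the limit along an ultrafilter that refines the inclusion order on these subtrees.
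An ultrapower of $\ell^q$ is isometric to a space $L^q(\mu)$, see \cite{heinrich}.
So we get a map $\Phi\colon\mathcal T\to L^q(\mu)$ such that
\[|\Phi(v)-\Phi(w)|\ge|f(v)-f(w)|\]
for all $v$ and $w$, and $|\Phi(v)-\Phi(w)|\le C\cdot|f(v)-f(w)|$ for adjacent $v$ and $w$.

By the first inequality, the formula $\pi(\Phi(v))=f(v)$ defines a short map from the image of $\Phi$ onto $X$.
For any vertex $v$ and any point $x\ne f(v)$, there is a vertex $w$ adjacent to $v$ with $f(w)=x$.
By the second inequality, $\pi$ has the required lifting property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fork}]
Choose $r$ such that $p<r<q$.
The modulus in Proposition~\ref{prop:fork} does not exceed $\const\cdot\eps^{-r}$.
Apply the reduction in Section~\ref{sec:forecasts}, Proposition~\ref{prop:model}(a) and Lemma~\ref{lem:quotient}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alexandrov}]
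Let $p=2$.
Apply the tripod comparison with center $z$ to the points $w,z,x,y\in X$.
We get $\tilde w,\tilde z,\tilde x,\tilde y\in\HH$ with the same distances to the center, and with the other distances at least as large.
Therefore
\[\ex(w,z,x)\ge\ex(\tilde w,\tilde z,\tilde x)=\tfrac12\cdot|\tilde w-2\tilde z+\tilde x|^2,\]
and the same holds for $y$.
Since
\[|x-y|\le|\tilde x-\tilde y|\le|\tilde w-2\tilde z+\tilde x|+|\tilde w-2\tilde z+\tilde y|,\]
the $2$-fork inequality holds with $K=4$.
So (i) follows from Theorem~\ref{thm:fork}.

To get (ii), apply Propositions~\ref{prop:fork} and~\ref{prop:model}(b) to the tree with unit edges constructed in Section~\ref{sec:forecasts}.
In this tree the distance between $v$ and $w$ is at most $3\lambda$.
Since $\lambda\ge d$, we have $\log(6\lambda/d)\le3\cdot\log(2\lambda/d)$.
It remains to rescale the model array.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
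The implication (a)$\Rightarrow$(b), for every $q>p+1$, follows from the reduction in Section~\ref{sec:forecasts} and Propositions~\ref{prop:markov} and~\ref{prop:model}(a).
Lemma~\ref{lem:quotient} gives (b)$\Rightarrow$(c), and (c)$\Rightarrow$(d) is evident.

The implication (d)$\Rightarrow$(a) is known.
By the theorem of Gilles Pisier \cite{pisier}, a superreflexive space has an equivalent norm with modulus of convexity of power type $p$ for some $p\in[2,\infty)$.
According to \cite{MN}, such a space is Markov $p$-convex, and so is any Lipschitz quotient of its subset.
\end{proof}

\section{Remarks}

\parbf{On the exponent $2$.}
The proof of Theorem~\ref{thm:alexandrov} loses logarithms in two places.
One is Lemma~\ref{lem:excess}.
The other is the passage from \eqref{eq:lower} to \eqref{eq:upper}:
revisions at different scales may add up in $X$, while in the model they occupy different coordinates.

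\begin{question}
Is there an absolute constant $C$ such that every nonnegatively curved length space satisfies all tree comparisons in $\HH$ with constant $C$?
\end{question}

Our argument uses curvature only through the fork inequality.
It does not use gradient flows or Markov type, and these might help.

\parbf{On the exponent $p+1$.}
Inequality \eqref{eq:markov} controls the distance between two branches on average over time, while a model array has to separate them at every moment.
This is the source of the extra unit in Lemma~\ref{lem:one-block}.

\begin{question}
Is the bound $q>p+1$ in the main theorem optimal?
\end{question}

\parbf{On group actions.}
The map $\Phi$ in Lemma~\ref{lem:quotient} depends on the root, and it need not be equivariant with respect to the deck transformations.
An equivariant version would give a bi-Lipschitz answer to the question about group quotients in \cite{LPZ}.

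\begin{question}
Fix $q\ge 2$.
Does every nonnegatively curved length space admit a bi-Lipschitz embedding in a quotient of an $L^q$-space by a group of isometries?
\end{question}

\end{document}
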